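\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{\it Remark\/}

\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\DD}{{\mathbb{D}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\re}{\mathop{{\rm Re}}}
\newcommand{\supp}{\mathop{{\rm supp}}}

\begin{document}

\title[The Hardy constant of simply connected domains]{A renormalized
Koebe inequality and the Hardy constant of simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H^*$ be the largest constant with which Hardy's inequality holds on
every simply connected plane domain. It was known that $H^*$ lies
between Ancona's constant $1/16$ and the Hardy constant $0.205\dots$ of
the slit plane. We prove that $1/13\leq H^*<0.18$. Thus Ancona's
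constant is not sharp, and the slit plane is not extremal. The lower
bound is obtained by correcting the Hardy weight by a divergence, built
from the maximal solution of the Liouville equation. The upper bound
follows from a relation between $H^*$ and the integral means of
univalent functions. The exact value of $H^*$ is not determined.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{Hardy's inequality and Ancona's constant}

Throughout, $\Omega\subsetneq\CC$ is a simply connected domain, and
$\delta$ is the distance to $\pa\Omega$. The Hardy constant $H(\Omega)$
is the largest number such that\footnote{Test functions are real.
Integrals over plane domains are taken with respect to area.}
\[
\int_\Omega|\nabla\phi|^2\geq H(\Omega)\int_\Omega\frac{\phi^2}{\delta^2}
\quad\text{for all }\phi\in C_c^\infty(\Omega).
\]
Let $H^*$ be the infimum of $H(\Omega)$ over all such domains.

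Ancona \cite{A} proved in 1986 that $H^*\geq1/16$. In the other
direction, Davies \cite{D1} found that the plane slit along a half-line
has Hardy constant $c_{2\pi}=0.205\dots$. Finding $H^*$, or narrowing
the interval $[1/16,c_{2\pi}]$, is the first open problem in the review
\cite{B}. In particular, it was not known whether either endpoint is the
true value. We show that neither is.
\begin{theorem}\label{th:low}
For every simply connected domain $\Omega\subsetneq\CC$ and every
$\phi\in C_c^\infty(\Omega)$,
\[
\int_\Omega|\nabla\phi|^2\geq\frac1{13}\int_\Omega\frac{\phi^2}{\delta^2}.
\]
\end{theorem}
\begin{theorem}\label{th:up}
There is a bounded simply connected domain with $H(\Omega)<0.18$. It may
be chosen to have analytic boundary, or to be a polygon.
\end{theorem}
\begin{remark}
The earlier improvements of $1/16$ known to us all restrict the domain.
Convex domains have $H(\Omega)=1/4$. Laptev and Sobolev \cite{LS}
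obtained $H(\Omega)\geq\pi^2/(4\theta^2)$ when every boundary point is
the vertex of a sector of angle $\theta$ containing $\Omega$. Barbatis
and Tertikas \cite{BT} proved that a non-convex quadrilateral has the
same Hardy constant as the sector determined by its largest angle; see
\cite{BT2} for further examples. Since every sector has Hardy constant
at least $c_{2\pi}$, Th.~\ref{th:up} shows that this rule fails for
general polygons.
\end{remark}
\begin{remark}
The comparison with the slit plane does not depend on a numerical
evaluation of $c_{2\pi}$. On $\CC\setminus(-\infty,0]$, use polar
coordinates and write $c=\cos^2(\theta/2)$. Then $r^2/\delta^2$ equals
$1$ for $c\geq1/2$, and $1/(4c(1-c))$ for $c\leq 1/2$. In both cases it
is at most $(3+1/c)/4$. The positive function
$\psi=\cos^{3/4}(\theta/2)$ satisfies
$-r^2\Delta\psi=\frac3{64}(3+1/c)\psi$. Hence $c_{2\pi}\geq3/16>0.18$.
\end{remark}

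\subsection{A renormalized Koebe inequality}

Let $f$ map the unit disk $\DD$ conformally onto $\Omega$. The conformal
radius $R$ is defined by $R(f(\zeta))=(1-|\zeta|^2)|f'(\zeta)|$, and
$u_\Omega=-\ln R$ is the maximal solution of the Liouville equation
$\Delta u=4e^{2u}$ in $\Omega$. Ancona's bound results from the two
inequalities
\begin{equation}\label{eq:anc}
\int_\Omega|\nabla\phi|^2\geq\int_\Omega\frac{\phi^2}{R^2},
\qquad
\frac1{\delta^2}\leq\frac{16}{R^2}.
\end{equation}
The first is Hardy's inequality on the half-plane, transplanted to
$\Omega$, and the second is Koebe's one-quarter theorem. Each of them is
sharp.

On smooth domains, Kichenassamy \cite{K}
replaces $u_\Omega$ by the remainder\footnote{In \cite{K}, $\delta$ is
smoothed away from the boundary. We do not need to do so.}
\[
w=u_\Omega+\ln(2\delta),
\]
removes a divergence from the Lagrangian, and controls $w$ by means of
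Hardy's inequality. Our renormalization, formally similar, acts on the Hardy weight
itself. The correction is a divergence formed from $u_\Omega$, and it is
estimated in terms of $w$ alone.
\begin{theorem}\label{th:koebe}
At every point of a simply connected domain $\Omega\subsetneq\CC$,
\begin{equation}\label{eq:koebe}
\frac1{\delta^2}+\frac5{132}\,\Delta\bigl(|\nabla R|^2\bigr)
\leq\frac{424}{33}\,\frac1{R^2}.
\end{equation}
\end{theorem}
Thus, modulo the Laplacian of a bounded function, the constant $16$ in
(\ref{eq:anc}) drops to $424/33=12.84\dots$. We shall see that this
Laplacian can be absorbed at a very small cost, which gives
Th.~\ref{th:low}.

\subsection{Hardy's inequality and integral means}

Let $\cS$ be the class of univalent functions
$f(\zeta)=\zeta+a_2\zeta^2+a_3\zeta^3+\cdots$ in $\DD$. For $t>0$ and
$0<r<1$, define
\[
M_t(r):=\sup_{f\in\cS}\frac1{2\pi}\int_0^{2\pi}
|f'(re^{i\theta})|^{-t}\,d\theta .
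\]
By the distortion theorem, $1\leq M_t(r)<\infty$. The growth of $M_t$ is
limited by $H^*$:
\begin{theorem}\label{th:means}
If $0<t<2\sqrt{H^*}$, then $M_t(r)=O((1-r)^{t-1})$ as $r\to1$.
\end{theorem}
Th.~\ref{th:up} is proved by showing that this estimate fails for
$t=0.848$.
\begin{remark}
The proof of Th.~\ref{th:means} follows the method by which Davies
\cite{D2} derives boundary decay from Hardy's inequality. To produce
large integral means, we compose root transforms of a fixed self-map of
the disk. This device is found in the work of Kayumov \cite{Ka} and,
with slit maps and random rotations, in that of Beliaev and Smirnov
\cite{BS}. We prove all the estimates we need for it.
\end{remark}

\subsection{Organization of the paper}

Theorems \ref{th:koebe} and \ref{th:low} are proved in Section
\ref{sec:low}, and Theorems \ref{th:means} and \ref{th:up} in Section
\ref{sec:up}. The last proof uses a self-map of the disk which is
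constructed in Section \ref{sec:slit}. The concluding remarks explain
the choice of the correction in (\ref{eq:koebe}), and what is left open.

\section{The lower bound}
\label{sec:low}

We write
\[
W:=e^{-2w}=\frac{R^2}{4\delta^2},\qquad
X:=\frac14|\nabla R|^2,\qquad
D:=\frac{R^2}4\,\Delta X .
\]
The function $X$ is smooth. Schwarz's lemma and Koebe's theorem give
$1/4\leq W\leq4$. Inequality (\ref{eq:koebe}) is equivalent to
\begin{equation}\label{eq:DW}
D\leq21.2-6.6\,W .
\end{equation}
We use two classical coefficient bounds for $f\in\cS$:
\begin{equation}\label{eq:class}
|a_2|\leq2,\qquad |a_3-\tfrac23a_2^2|\leq1+2e^{-4}.
\end{equation}
The first is Bieberbach's. The second is the case $\mu=2/3$ of the
Fekete--Szeg\H o inequality $|a_3-\mu a_2^2|\leq1+2e^{-2\mu/(1-\mu)}$,
valid for $0\leq\mu<1$; see \cite{FS,Du}.

\subsection{An auxiliary result}

The next lemma is a form of Lebedev's area theorem for
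Bieberbach--Eilenberg functions \cite{L}. We include its short proof.
\begin{lemma}\label{lem:area}
Let $p>0$, and assume that $f\in\cS$ omits the value $-1/(2p)$. Then
there are complex numbers $\beta_1$ and $\beta_2$ such that
\begin{gather}
a_2=p+\beta_1,\qquad
3a_3-2a_2^2=\frac{p^2}4+2p\beta_1-\frac{\beta_1^2}2+3\beta_2,
\label{eq:coef}\\
|\beta_1|^2+2|\beta_2|^2\leq\ln(4/p^2).\label{eq:area}
\end{gather}
\end{lemma}
\begin{proof}
Let $\sigma=\sqrt{1+2pf}$, with $\sigma(0)=1$. This function omits $0$,
and it omits $-1$ because $f$ vanishes only at the origin. Hence
$h=(\sigma-1)/(\sigma+1)$ is holomorphic in $\DD$, omits $\pm1$, and
satisfies
\begin{equation}\label{eq:fh}
f=\frac2p\,\frac h{(1-h)^2}.
\end{equation}
In particular, $h$ is univalent, $h(0)=0$ and $h'(0)=p/2$. Write
\[
h(\zeta)=\frac{p\zeta}2\exp\Bigl(\sum_{n\geq1}\beta_n\zeta^n\Bigr).
\]
Expanding (\ref{eq:fh}) gives $a_2=p+\beta_1$ and
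$a_3=\frac34p^2+2p\beta_1+\frac12\beta_1^2+\beta_2$, whence
(\ref{eq:coef}).

If $h(\zeta_1)h(\zeta_2)=1$, then $f(\zeta_1)=f(\zeta_2)$ by
(\ref{eq:fh}), so that $\zeta_1=\zeta_2$ and $h(\zeta_1)=\pm1$, which is
impossible. Therefore, for $r<1$, the Jordan domain $U=h(r\DD)$ does not
meet its image under $z\mapsto1/z$. This map is an isometry of the
metric $|dz|/|z|$, in which the annulus $\{\ep<|z|<1/\ep\}$ has area
$4\pi\ln(1/\ep)$. For small $\ep$, the set $U\cap\{|z|>\ep\}$ lies in
this annulus, and so has area at most $2\pi\ln(1/\ep)$. By Stokes'
formula, this means that
\[
0\geq\int_{\pa U}\ln|z|\;d\arg z
=2\pi\ln\frac{pr}2+\pi\sum_{n\geq1}n|\beta_n|^2r^{2n}.
\]
Letting $r\to1$, we obtain (\ref{eq:area}).
\end{proof}

\subsection{Proof of Theorem \ref{th:koebe}}

{\bf Step 1: Reduction to coefficients.} The quantities $W$, $X$ and $D$
are invariant under similarities. It is therefore enough to prove
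(\ref{eq:DW}) at the point $0$, when $\Omega=f(\DD)$ with $f\in\cS$, and
a boundary point nearest to $0$ lies on the negative real axis. This
point is $-1/(2p)$, where $p=\sqrt{W(0)}$.

Differentiating the definition of $R$, we find
\[
X\circ f=|A|^2,\qquad
A(\zeta):=(1-|\zeta|^2)\frac{f''(\zeta)}{2f'(\zeta)}-\bar\zeta .
\]
Let $\tau=3a_3-2a_2^2$. At $\zeta=0$, we have $A=a_2$, $A_\zeta=\tau$,
$A_{\bar\zeta}=-1$ and $A_{\zeta\bar\zeta}=-a_2$. Since
$R(0)=f'(0)=1$, it follows that, at the origin,
\begin{equation}\label{eq:D}
X=|a_2|^2,\qquad
D=\pa_\zeta\pa_{\bar\zeta}|A|^2=|\tau|^2-2|a_2|^2+1 .
\end{equation}
As the point was arbitrary, (\ref{eq:class}) also shows that
\begin{equation}\label{eq:X}
0\leq X\leq4\quad\text{in }\Omega .
\end{equation}

{\bf Step 2: The case $W\leq1.69$.} Here $p\leq1.3$. The function
$f/(1+2pf)$ belongs to $\cS$ and has second coefficient $a_2-2p$. Hence
$|a_2|\geq2(p-1)_+$. By (\ref{eq:class}),
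$|\tau|^2\leq9(1+2e^{-4})^2<9.68$. Therefore,
\[
D+6.6\,W\leq10.68-8(p-1)_+^2+6.6\,p^2 .
\]
The right-hand side increases on $[0,1.3]$, and equals $21.114$ at
$p=1.3$. This proves (\ref{eq:DW}) in this case.

{\bf Step 3: The case $1.69\leq W\leq4$.} With the notation of Lemma
\ref{lem:area}, set
\[
L=\ln\frac4W,\quad y=|\beta_1|^2,\quad v=p\re\beta_1,\quad
\tau_0=\frac W4+2p\beta_1-\frac{\beta_1^2}2 .
\]
Then $0\leq y\leq L$, $v^2\leq Wy$ and $|a_2|^2=W+y+2v$. Expanding
$|\tau_0|^2$, and adding the nonnegative term $(Wy-v^2)/4$, we find
\begin{align*}
|\tau_0|^2&=\frac{W^2}{16}+\frac{17}4Wy+\frac{y^2}4+(W-2y)v-\frac12v^2\\
&\leq\frac{W^2}{16}+\frac92Wy+\frac{y^2}4+(W-2y)v-\frac34v^2 .
\end{align*}
Let $\Lambda>1$. Since $\tau=\tau_0+3\beta_2$, inequality
(\ref{eq:area}) gives
\[
|\tau|^2\leq\Lambda|\tau_0|^2+\frac{9\Lambda}{\Lambda-1}|\beta_2|^2
\leq\Lambda|\tau_0|^2+\frac{9\Lambda}{2(\Lambda-1)}(L-y).
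\]
Insert these bounds in (\ref{eq:D}). The terms which contain $v$ are
\[
\Lambda\Bigl[\Bigl(W-2y-\frac4\Lambda\Bigr)v-\frac34v^2\Bigr]
\leq\frac\Lambda3\Bigl(W-2y-\frac4\Lambda\Bigr)^2 .
\]
Collecting terms, we obtain $D\leq P_\Lambda(W,y)$, where
\[
P_\Lambda(W,y):=\frac{19\Lambda}{48}(W^2+8Wy+4y^2)-\frac{14}3W
+\frac{10}3y+\frac{16}{3\Lambda}+1+\frac{9\Lambda(L-y)}{2(\Lambda-1)} .
\]
This expression is convex in $y$, so that
\[
D\leq\max\{P_\Lambda(W,0),\,P_\Lambda(W,L)\}.
\]
Both entries of the maximum are convex functions of $W\in(0,4]$. Indeed,
$L$ is convex, and
\[
\frac{d^2}{dW^2}(W^2+8WL+4L^2)
=2\Bigl(1-\frac2W\Bigr)^2+\frac{8L}{W^2}\geq0 .
\]
We take $\Lambda=3/2$ on $[1.69,3]$ and $\Lambda=4/3$ on $[3,4]$. By
convexity, only the endpoints have to be checked. For $W=1.69$, $3$ and
$4$, we have $L=0.86156\dots$, $0.28768\dots$ and $0$ respectively. In
the following table, the values of $P_\Lambda$ are rounded upward.
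\[
\begin{array}{cc|rr|r}
\Lambda&W&P_\Lambda(W,0)&P_\Lambda(W,L)&21.2-6.6\,W\\ \hline
3/2&1.69&10.00&9.92&10.046\\
3/2&3&-0.21&1.16&1.400\\
4/3&3&0.93&0.53&1.400\\
4/3&4&-5.22&-5.22&-5.200
\end{array}
\]
In each row, the last entry exceeds the two preceding ones. Inequality
(\ref{eq:DW}) follows.\qed

\subsection{Proof of Theorem \ref{th:low}}

{\bf Step 1: A weighted form of the first inequality
(\ref{eq:anc}).} Let $g$ be smooth and positive in $\Omega$, let
$\kappa>0$ be a constant, and set $\alpha=\kappa/g^2$. We claim that,
for $\phi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:g}
\int_\Omega|\nabla\phi|^2\geq
\int_\Omega\Bigl[\frac{4\alpha(1-\alpha)}{R^2}-\frac{\Delta g}g\Bigr]\phi^2 .
\end{equation}
Both sides are conformally invariant. We may therefore assume that
$\Omega$ is the half-plane $\{x_2>0\}$, where $R=2x_2$. Write
$\phi=g\psi$. Integration by parts gives
\[
\int|\nabla\phi|^2=\int g^2|\nabla\psi|^2-\int\frac{\Delta g}g\phi^2,
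\]
and also
\[
0\leq\int\Bigl(g\,\pa_2\psi-\frac{\kappa\psi}{gx_2}\Bigr)^2
=\int g^2(\pa_2\psi)^2-\int\frac{\kappa\psi^2}{x_2^2}
+\int\frac{\kappa^2\psi^2}{g^2x_2^2}.
\]
Since $\kappa\psi^2=\alpha\phi^2$, the claim follows.

{\bf Step 2: Choice of the weight.} Take
\[
g=85+X,\qquad\kappa=87^2/2 .
\]
By (\ref{eq:X}), $85\leq g\leq89$. Hence $|\alpha-\frac12|<0.024$, and
$\alpha(1-\alpha)=\frac14-(\alpha-\frac12)^2>0.2494$. Using
(\ref{eq:DW}), we find
\[
\frac{4\alpha(1-\alpha)}{R^2}-\frac{\Delta g}g
\geq\frac4{R^2}\Bigl[0.2494+\frac{6.6\,W-21.2}g\Bigr].
\]
The last bracket is at least $W/13$. To see this, fix $g\in[85,89]$.
Both sides are affine in $W\in[1/4,4]$, and the two endpoints are
settled by
\[
0.2494-\frac{19.55}{85}=0.0194>\frac1{52},\qquad
0.2494+\frac{5.2}{89}>0.3078>\frac4{13}.
\]
Since $4W/R^2=1/\delta^2$, the theorem follows from (\ref{eq:g}).\qed

\section{The upper bound}
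\label{sec:up}

For $f\in\cS$, the function $|f'|^{-t}$ is subharmonic. Its mean over
the circle $|\zeta|=r$ is therefore nondecreasing in $r$. This fact is
used in both proofs below.

\subsection{Proof of Theorem \ref{th:means}}

Since $H^*\leq1/4$, we have $t<1$. The constants $C_j$ below do not
depend on $f\in\cS$. Replacing $f$ by $f(\rho\zeta)/\rho$, and letting
$\rho\uparrow1$ at the end, we may assume that $f$ is univalent in a
neighborhood of $\overline\DD$. On $\Omega=f(\DD)$, define
\[
G(f(\zeta))=\min\{1,\ln(1/|\zeta|)\},\qquad
\psi=(\delta+\ep)^{-t/2},
\]
where $\ep>0$. Both functions are Lipschitz on $\overline\Omega$, and
$G$ vanishes on $\pa\Omega$. Thus $G\psi\in H^1_0(\Omega)$, a space to
which Hardy's inequality extends by density. We have
\[
|\nabla(G\psi)|^2=\nabla G\cdot\nabla(G\psi^2)+G^2|\nabla\psi|^2,
\qquad|\nabla\psi|\leq\frac{t\psi}{2\delta}.
\]
Computing in polar coordinates in $\DD$, we find
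\[
\int_\Omega\nabla G\cdot\nabla(G\psi^2)
=\int_0^{2\pi}\psi^2(f(e^{-1+i\theta}))\,d\theta\leq C_1,
\]
because $\delta\geq R/4$, and $R\circ f$ is bounded below on
$|\zeta|=1/e$ by the distortion theorem. Hardy's inequality for $G\psi$
now yields
\[
\Bigl(H^*-\frac{t^2}4\Bigr)\int_\Omega\frac{G^2\psi^2}{\delta^2}\leq C_1 .
\]
Let $\ep\to0$. At the point $f(\zeta)$, we have $G\geq1-|\zeta|$ and
$\delta\leq R\leq2(1-|\zeta|)|f'(\zeta)|$. Changing variables, we obtain
\[
\int_\DD(1-|\zeta|)^{-t}|f'(\zeta)|^{-t}\leq C_2 .
\]
Restrict this integral to $r<|\zeta|<1$, where $r\geq1/2$. By the
monotonicity of the means,
\[
(1-r)^{1-t}\int_0^{2\pi}|f'(re^{i\theta})|^{-t}\,d\theta\leq C_3,
\]
which is the desired estimate.\qed

\subsection{Proof of Theorem \ref{th:up}}

{\bf Step 1: A slit map.} Fix
\begin{equation}\label{eq:ts}
t=0.848,\qquad s=0.0421 .
\end{equation}
Section \ref{sec:slit} provides a univalent map $\Phi:\DD\to\DD$ such
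that:
\begin{enumerate}
\item[(S1)] $\Phi(0)=0$ and $\Phi'(0)=1/17$;
\item[(S2)] $|\Phi(z)|\geq e^{-100s}$ for $|z|=e^{-s}$;
\item[(S3)] the mean $I$ of $|\Phi(z)/(z\Phi'(z))|^t$ over the circle
$|z|=e^{-s}$ satisfies $I>100^{1-t}$.
\end{enumerate}

{\bf Step 2: Composition.} For an integer $n\geq1$, the root transform
$\Phi_n(z)=z\,(\Phi(z^n)/z^n)^{1/n}$ is a univalent self-map of $\DD$,
with $\Phi_n'(0)=17^{-1/n}$. By Schwarz's lemma,
\[
\frac1{|\Phi_n'(z)|}\geq\Bigl|\frac{\Phi_n(z)}{z\Phi_n'(z)}\Bigr|
=\Bigl|\frac{\Phi(z^n)}{z^n\Phi'(z^n)}\Bigr| .
\]
Thus, on the circle $|z|=e^{-s/n}$, the mean of $|\Phi_n'|^{-t}$ is at
least $I$, and $|\Phi_n|\geq e^{-100s/n}$.

If $f\in\cS$ and $|\lambda|=1$, the function
$f_\lambda=17^{1/n}\bar\lambda f(\lambda\Phi_n)$ belongs to $\cS$, and
\[
|f_\lambda'(z)|^{-t}
=17^{-t/n}\,|f'(\lambda\Phi_n(z))|^{-t}\,|\Phi_n'(z)|^{-t}.
\]
Average this identity first over $\lambda$, and then over
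$|z|=e^{-s/n}$. For each such $z$, the average of
$|f'(\lambda\Phi_n(z))|^{-t}$ over $\lambda$ is at least the mean of
$|f'|^{-t}$ over the circle of radius $e^{-100s/n}$. Taking the supremum
over $f$, we find
\[
M_t(e^{-s/n})\geq17^{-t/n}\,I\,M_t(e^{-100s/n}).
\]
Apply this with $n=100,100^2,\dots,100^j$. For $r_j=\exp(-s\,100^{-j})$,
we obtain
\[
M_t(r_j)\geq17^{-t/99}\,I^j .
\]
By (S3), $(1-r_j)^{1-t}M_t(r_j)\to\infty$. Th.~\ref{th:means} therefore
forces
\[
H^*\leq t^2/4=0.179776<0.18 .
\]

{\bf Step 3: Bounded domains.} By Step 2, there are a simply connected
domain $\Omega=f(\DD)$ and a function $\phi\in C_c^\infty(\Omega)$ such
that $\int|\nabla\phi|^2<0.18\int\phi^2/\delta^2$. This inequality
persists on every subdomain containing $\supp\phi$, because the distance
to the boundary can only decrease. For $r$ close to $1$, the analytic
Jordan domain $f(r\DD)$ is such a subdomain. So is the interior of a
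sufficiently fine polygon inscribed in its boundary.\qed

\section{Construction of the slit map}
\label{sec:slit}

In this section, $t$ and $s$ are given by (\ref{eq:ts}).

\subsection{Definition and first properties}

The function $z/(1+z)^2$ maps $\DD$ conformally onto
$\CC\setminus[\frac14,\infty)$, which is star-shaped with respect to
$0$. Hence the equation
\begin{equation}\label{eq:Phi}
\frac{\Phi}{(1+\Phi)^2}=\frac1{17}\,\frac z{(1+z)^2}
\end{equation}
defines a univalent self-map of $\DD$ which satisfies (S1). It is the
classical Pick map onto the disk with a radial slit.

Equation (\ref{eq:Phi}) may be written $\Phi+1/\Phi=17(z+1/z)+32$. For
$|z|=e^{-s}$, it follows that
\[
1/|\Phi|\leq34\cosh s+33<67.1<e^{4.21},
\]
which proves (S2). Next, let $Z=(1+z)/(1-z)$. From (\ref{eq:Phi}) and
its logarithmic derivative, we find
\[
\Bigl(\frac{1-\Phi}{1+\Phi}\Bigr)^2=\frac{16+Z^{-2}}{17},\qquad
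\frac{z\Phi'}\Phi\,\frac{1-\Phi}{1+\Phi}=\frac1Z .
\]
Therefore,
\begin{equation}\label{eq:Z}
\Bigl(\frac\Phi{z\Phi'}\Bigr)^2=\frac{16}{17}\Bigl(Z^2+\frac1{16}\Bigr).
\end{equation}

\subsection{A boundary integral}

Define
\[
\chi(\rho)=\frac{(1-\rho^2/16)_+^{t/2}}{1+\rho^2},\qquad
J=\frac2\pi\int_0^\infty\rho^{-t}\chi(\rho)\,d\rho .
\]
\begin{lemma}\label{lem:J}
We have $J>4.169$.
\end{lemma}
\begin{proof}
The substitution $\rho=1/\eta$ gives
\[
J=\frac2\pi\int_{1/4}^\infty\Bigl(\eta^2-\frac1{16}\Bigr)^{t/2}
\frac{d\eta}{1+\eta^2}.
\]
The principal branch of $(Z^2+\frac1{16})^{t/2}$ is holomorphic for
$\re Z>0$, extends continuously to the imaginary axis, and is $O(|Z|^t)$
at infinity. Since $t<1$, its real part is given by Poisson's formula.
At $Z=1$, this formula reads
\[
\Bigl(\frac{17}{16}\Bigr)^{t/2}=J\cos\frac{\pi t}2+J',\qquad
J':=\frac2\pi\int_0^{1/4}\Bigl(\frac1{16}-\eta^2\Bigr)^{t/2}
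\frac{d\eta}{1+\eta^2}.
\]
By H\"older's inequality,
\[
J'\leq\frac2\pi\,4^{-1-t}\int_0^1(1-\eta^2)^{t/2}\,d\eta
\leq\frac1{2\pi}\Bigl(\frac\pi{16}\Bigr)^t<0.04003 .
\]
Since $(17/16)^{t/2}>1.02603$ and $0<\cos(\pi t/2)<0.2365$, we conclude
that $J>0.986/0.2365>4.169$.
\end{proof}

\subsection{Proof of (S3)}

Let $z=e^{-s+i\theta}$ and $\xi=\tan(\theta/2)$. Set $T=0.0211$, so that
$T>\tanh(s/2)$, and $\rho=\sqrt{T^2+\xi^2}$. Then
\[
|Z|^2=\frac{1+\xi^2\tanh^2(s/2)}{\tanh^2(s/2)+\xi^2}\geq\frac1{\rho^2},
\qquad\text{hence}\qquad
\frac{|Z^2+\frac1{16}|^{t/2}}{1+\xi^2}\geq\rho^{-t}\chi(\rho).
\]
Since $d\theta=2\,d\xi/(1+\xi^2)$, equation (\ref{eq:Z}) yields
\[
\Bigl(\frac{17}{16}\Bigr)^{t/2}I\geq
\frac2\pi\int_T^\infty\rho^{-t}\chi(\rho)\,
\frac{\rho\,d\rho}{\sqrt{\rho^2-T^2}}
=J-\frac2\pi(E_1-E_2),
\]
where
\[
E_1=\int_0^T\rho^{-t}\chi(\rho)\,d\rho,\qquad
E_2=\int_T^\infty\rho^{1-t}\chi(\rho)
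\Bigl(\frac1{\sqrt{\rho^2-T^2}}-\frac1\rho\Bigr)d\rho .
\]
As $\chi\leq1$, we have $E_1\leq T^{1-t}/(1-t)$. The function $\chi$ is
nonincreasing, and $\chi(5T)\geq1-\frac{17}{16}(5T)^2>0.988$. Keeping
only the range $T<\rho<5T$ in $E_2$, we find
\[
E_2\geq0.988\,T^{1-t}\ln\Bigl(1+\frac{\sqrt{24}}5\Bigr)>0.67\,T^{1-t}.
\]
Since $T^{1-t}<0.5563$, it follows that
\[
\frac2\pi(E_1-E_2)
<\frac2\pi\cdot0.5563\cdot\Bigl(\frac1{0.152}-0.67\Bigr)<2.093 .
\]
Lemma \ref{lem:J} now gives $(17/16)^{t/2}I>2.076$. On the other hand,
\[
(17/16)^{t/2}\,100^{1-t}<1.0261\cdot2.0138<2.067 .
\]
This proves (S3), and the construction is complete.

\section{Concluding remarks}

The correction in (\ref{eq:koebe}) is suggested by the case of equality
in Koebe's theorem, which occurs only on the axis of a slit plane. The
ratio $R/\delta$ has a ridge along this axis, so that its local averages
are smaller than its maximum. One cannot exploit this by differentiating
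$w$ twice in a general domain: the singular part of $\Delta\delta$ has
the wrong sign. The function $|\nabla R|^2$ is always smooth, and has
the same ridge. On the axis, $W=4$ and $D=-6$. This shows, incidentally,
that the number $424$ in (\ref{eq:koebe}) cannot be replaced by one
smaller than $408$. The correction costs little in (\ref{eq:g}) because
$\alpha(1-\alpha)$ is stationary at $\alpha=1/2$.

The exact value of $H^*$ remains unknown, and we do not claim that
either of our bounds is optimal. Th.~\ref{th:means} converts lower
bounds for integral means into upper bounds for $H^*$. For instance,
Kraetzer's conjecture \cite{Kr} predicts
$M_t(r)=(1-r)^{-t^2/4+o(1)}$ for $0<t<1$. If this holds, then
$H^*\leq3-2\sqrt2=0.1715\dots$.

\begin{thebibliography}{99}

\bibitem{A} A. Ancona, On strong barriers and an inequality of Hardy for
domains in $\mathbb R^n$, \emph{J. London Math. Soc.} (2) {\bf 34}
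(1986), 274--290.

\bibitem{B} G. Barbatis, The Hardy constant: a review, arXiv:2311.08017.

\bibitem{BT} G. Barbatis and A. Tertikas, On the Hardy constant of
non-convex planar domains: the case of the quadrilateral, \emph{J.
Funct. Anal.} {\bf 266} (2014), 3701--3725.

\bibitem{BT2} G. Barbatis and A. Tertikas, On the Hardy constant of some
non-convex planar domains, arXiv:1409.3677.

\bibitem{BS} D. Beliaev and S. Smirnov, Random conformal snowflakes,
\emph{Ann. of Math.} (2) {\bf 172} (2010), 597--615.

\bibitem{D1} E. B. Davies, The Hardy constant, \emph{Quart. J. Math.
Oxford} (2) {\bf 46} (1995), 417--431.

\bibitem{D2} E. B. Davies, Sharp boundary estimates for elliptic
operators, \emph{Math. Proc. Cambridge Philos. Soc.} {\bf 129} (2000),
165--178.

\bibitem{Du} P. L. Duren, \emph{Univalent Functions}, Springer, New
York, 1983.

\bibitem{FS} M. Fekete and G. Szeg\H o, Eine Bemerkung \"uber ungerade
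schlichte Funktionen, \emph{J. London Math. Soc.} {\bf 8} (1933),
85--89.

\bibitem{Ka} I. R. Kayumov, Lower estimates for integral means of
univalent functions, \emph{Ark. Mat.} {\bf 44} (2006), 104--110.

\bibitem{K} S. Kichenassamy, Renormalized variational principles and
Hardy-type inequalities, \emph{Differential Integral Equations} {\bf 19}
(2006), 437--448.

\bibitem{Kr} Ph. Kraetzer, Experimental bounds for the universal
integral means spectrum of conformal maps, \emph{Complex Variables
Theory Appl.} {\bf 31} (1996), 305--309.

\bibitem{LS} A. Laptev and A. V. Sobolev, Hardy inequalities for simply
connected planar domains, in \emph{Spectral Theory of Differential
Operators}, Amer. Math. Soc. Transl. Ser. 2, vol. 225, 2008, 133--140.

\bibitem{L} N. A. Lebedev, \emph{The Area Principle in the Theory of
Univalent Functions} (in Russian), Nauka, Moscow, 1975.

\end{thebibliography}

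\end{document}
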